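# From Jacobi to Macdonald–Koornwinder Polynomials: The Connection Problem for the Non-Stationary Heun and Calogero–Moser Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the non-stationary elliptic Calogero–Moser equation for an arbitrary root system. It includes the $BC_N$ Inozemtsev equation with five couplings and, for $N=1$, the non-stationary Heun equation. Its basic solutions are power series in the nome that reduce to Jacobi polynomials at $\tau=i\infty$. For every non-real level $\kappa$ we determine their transformation under $\tau\to-1/\tau$. It is an integral whose kernel is a Macdonald–Koornwinder polynomial with $q=e^{-2\pi i/\kappa}$, multiplied by explicit products of Gamma functions. In particular, the normalized solutions tend to Macdonald–Koornwinder polynomials as $\tau\to0$. For imaginary $\kappa$ the equation is a unitary evolution that carries the Jacobi basis exactly to the Macdonald–Koornwinder basis.

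## 1 Introduction

This paper concerns the non-stationary Heun equation and its many-variable versions. Atai and Langmann [1] solved this equation by formal power series in the nome $p=e^{\pi i\tau}$, starting from Jacobi polynomials, as a step towards a theory of the special functions it defines. The basic global question about a function defined by a series is the connection problem: how does it behave at the next singular point? Here that point is $p=1$. We solve this problem for all root systems and all non-real levels. At $p=1$ the series become Macdonald–Koornwinder polynomials, which in the Heun case are Askey–Wilson polynomials.

### 1.1 Background

Etingof and Kirillov [5] introduced affine Jack polynomials as series solutions of the non-stationary Calogero–Moser equation. At integrable levels these span a finite-dimensional representation of the modular group. For $\mathfrak{sl}_n$ and integer coupling, Kirillov [11] identified its $S$-matrix with values of Macdonald polynomials at roots of unity, using the Kazhdan–Lusztig–Finkelberg equivalence. Felder, Stevens and Varchenko [6] and Hara [7] computed it for $\mathfrak{sl}_2$ from integral representations. These are the closest earlier results.

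At other levels the finite-dimensional space is absent, and the modular transformation should be an integral. In rank one the solutions are Virasoro conformal blocks, and the expected kernel is that of Ponsot and Teschner [16]. Askey–Wilson polynomials occur among its degenerations [14], and transformations of Virasoro blocks are constructed from Liouville theory in [2]. Gauge theory predicts such kernels in higher rank, as partition functions of duality walls [9]. We know of no published proof for general root systems, or for the $BC_N$ equation with $N\ge2$, whose solution is posed as a problem in [1, Section 7].

### 1.2 Summary of results

Let $R$ be an irreducible reduced root system in a Euclidean space $V$ of dimension $r$. Denote its Weyl group, coroot lattice, weight lattice and dominant weights by $W$, $Q^\vee$, $P$, $P^+$. We consider

$$\Big(\frac{4\pi\beta}{i}\frac{\partial}{\partial\tau}-\Delta+U(x,\tau)\Big)\psi=0,\qquad x\in V_{\mathbb C},\quad \operatorname{Im}\tau>0,\tag{1.1}$$

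$$U=-\frac14\sum_{\alpha>0}(\alpha,\alpha)\sum_{\nu=0}^3g_{\alpha\nu}(g_{\alpha\nu}-1)\,(\log\theta_{\nu+1})''\big(\tfrac12(\alpha,x)\big).$$

The Jacobi theta functions $\theta_1,\dots,\theta_4$ vanish at $0,\frac12,\frac{1+\tau}2,\frac\tau2$ modulo $\mathbb Z+\tau\mathbb Z$. The couplings $g_{\alpha\nu}$ are real and $W$-invariant. The four couplings of $\alpha$ are equal unless $\alpha/2\in P$, in which case we call $\alpha$ *special*. The special roots are the long roots of $C_N$, $N\ge1$. We omit the index $\alpha$ when it is clear, and assume

$$g_0,g_1>0,\qquad |g_3-\tfrac12|<g_0+\tfrac12,\qquad |g_2-\tfrac12|<g_1+\tfrac12.\tag{1.2}$$

For four equal couplings this just means $g>0$.

For $R=C_N$ in standard coordinates, (1.1) is the $BC_N$ equation of [1] in the variables $2\pi x_j$, with $\kappa=-\beta$. The generalized eigenvalue has been absorbed into a factor depending on $\tau$.

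For $\beta\notin\mathbb R$ and $\lambda\in P^+$, equation (1.1) has a solution $\psi_\lambda$ that deforms the Heckman–Opdam Jacobi polynomial $J_\lambda$. Our main result, Theorem 3.1, expands $\psi_\lambda$ exactly in the series solutions attached to the cusp $\tau=0$. It implies

$$\lim_{\tau\to0}(-i\tau)^{-\epsilon}\psi_\lambda(x,\tau)=\mathcal N_\lambda\,w(x)\,P_\lambda(x).\tag{1.3}$$

Here $P_\lambda$ is the Macdonald–Koornwinder polynomial with $q=e^{2\pi i/\beta}$, and $\epsilon$, $\mathcal N_\lambda$, $w$ are explicit.

The proof runs from $\tau=0$ towards $\tau=i\infty$. We take $w$ times a symmetric polynomial as initial value, and show that the resulting solution is a finite triangular combination of the $\psi_\lambda$. Conservation of the $L^2$ inner product then forces the polynomials to be orthogonal for the Macdonald–Koornwinder weight. The wave packets and the majorant used below follow the harmonic analysis of Harish-Chandra and Gangolli; see [8, Chapter IV].

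### 1.3 Plan

Section 2 introduces the series solutions and the Gamma products. Section 3 states the key result and its special cases. Section 4 continues series solutions across a wall, and Section 5 proves the key result. Section 6 contains final remarks. Two technical lemmas are proved in the appendix.

## 2 Preliminaries

### 2.1 Notation

Throughout, $\beta\notin(-\infty,0]$ and $b=\sqrt\beta$ has positive real part. We write $x^2=(x,x)$ and

$$\beta_\alpha=\frac{2\beta}{(\alpha,\alpha)},\qquad \epsilon_\alpha=\frac1{4\beta_\alpha}\sum_{\nu=0}^3 g_{\alpha\nu}(g_{\alpha\nu}-1),\qquad \epsilon=\sum_{\alpha>0}\epsilon_\alpha .$$

The letters $c,C$ denote positive constants.

Let $A=\{u\in V:0<(\alpha,u)<1\text{ for all }\alpha>0\}$ be the fundamental alcove of $\widehat W=W\ltimes Q^\vee$. Let $d(u)$ be the distance from $u$ to the walls $(\alpha,u)\in\mathbb Z$. Writing $x=x_1+\tau x_2$ with $x_1,x_2\in V$, we use three domains in $(x,\tau)$:

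$$\mathcal T=\{x_2\in A\},\qquad \mathcal T^*=\{x_1\in A\},\qquad \mathcal S=\{|(\alpha,x_2)|<1\text{ for all }\alpha\}.$$

For an affine function $\omega=(k,\cdot)+n$ on $V$ put $\hat\omega=(k,x)+n\tau$ and $\mathbf e^\omega=e^{2\pi i\hat\omega}$. Fix $u_0\in A$ and put $|\omega|=\omega(u_0)$.

An affine root $a=(\alpha,\cdot)+n$, $n\in\mathbb Z$, is positive if it is positive on $A$. Its couplings are $(g_a,g_a')=(g_0,g_1)$ for even $n$ and $(g_3,g_2)$ for odd $n$. Then

$$U=\sum_{a>0}U_a,\qquad U_a=\frac{\pi^2(\alpha,\alpha)}4\Big(\frac{g_a(g_a-1)}{\sin^2(\pi\hat a/2)}+\frac{g_a'(g_a'-1)}{\cos^2(\pi\hat a/2)}\Big).\tag{2.1}$$

In $\mathcal T$, $U_a$ is a series in $\mathbf e^{ja/2}$, $j\ge1$, with coefficients $O(j)$. Only even $j$ are allowed unless $\alpha$ is special. Let $\Lambda_+$ be the monoid generated by the allowed frequencies $ja/2$, and write $U=\sum U_\omega\mathbf e^\omega$.

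The plane waves $e_z=\exp\big(\pi i\beta(2(z,x)-\tau z^2)\big)$ solve (1.1) with $U=0$. The group $\widehat W$ acts on solutions of (1.1): $W$ acts on $x$, and $\gamma\in Q^\vee$ sends $\psi$ to $e_\gamma\,\psi(x-\tau\gamma,\tau)$. An element $v\in\widehat W$ sends $e_z\mathbf e^\omega$ to $e_{vz}\mathbf e^{v\omega}$.

A star on a function means that $g_1$ and $g_3$ are exchanged. Jacobi's imaginary transformation gives

$$\tau^{-2}U^*(-x/\tau,-1/\tau)=U(x,\tau)-4\pi i\beta\epsilon/\tau.\tag{2.2}$$

Hence, if $\psi^*$ solves the starred equation, then (1.1) is solved by

$$(-i\tau)^{\epsilon-r/2}\,e^{\pi i\beta x^2/\tau}\,\psi^*(-x/\tau,-1/\tau).\tag{2.3}$$

### 2.2 Jacobi and Macdonald–Koornwinder polynomials

Put $m_\lambda=\sum_{\mu\in W\lambda}e^{-2\pi i(\mu,x)}$, and let $\mathcal P$ be the span of the $m_\lambda$. Write $\mu\le\lambda$ if $\lambda-\mu$ is a non-negative real combination of positive roots. Let

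$$\delta(x)=\prod_{\alpha>0}\delta_\alpha((\alpha,x)),\qquad \delta_\alpha(\zeta)=\big(2\sin\tfrac{\pi\zeta}2\big)^{g_0}\big(2\cos\tfrac{\pi\zeta}2\big)^{g_1},$$

with the branch that is positive on $A$. Put $\xi_\lambda=\lambda+\frac14\sum_{\alpha>0}(g_0+g_1)\alpha$.

Let $H_0$ be the limit of $-\Delta+U$ as $\tau\to i\infty$. The Jacobi polynomials $J_\lambda\in\mathcal P$ equal $m_\lambda$ plus lower terms and satisfy $H_0\delta J_\lambda=4\pi^2\xi_\lambda^2\,\delta J_\lambda$. The functions $\delta J_\lambda$ form an orthogonal basis of $L^2(A)$ [10].

Put $q^y=e^{2\pi iy/\beta}$, $q_\alpha=q^{(\alpha,\alpha)/4}$, $X_\alpha=e^{\pi i(\alpha,x)}$, and

$$(t_{\alpha1},\dots,t_{\alpha4})=\big(q_\alpha^{(g_0+g_3)/2},\ q_\alpha^{(1+g_0-g_3)/2},\ -q_\alpha^{(g_1+g_2)/2},\ -q_\alpha^{(1+g_1-g_2)/2}\big).\tag{2.4}$$

If $\beta\in-i\mathbb R_+$, then $0<q<1$, and (1.2) gives $|t_{\alpha l}|<1$. The Macdonald–Koornwinder polynomials $P_\lambda\in\mathcal P$ equal $m_\lambda$ plus lower terms and are pairwise orthogonal on $A$ for the weight

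$$\mathsf M(x)=\prod_{\alpha\in R}\frac{(X_\alpha^2;q_\alpha)_\infty}{\prod_{l=1}^4(t_{\alpha l}X_\alpha;q_\alpha)_\infty}.$$

Their coefficients are rational in the parameters [13, 15]. They therefore extend meromorphically in $\beta$. They have no poles at non-real $\beta$, where the eigenvalues of the Macdonald operators separate the dominant weights.

### 2.3 Basis functions

A series $e_z\sum_{\omega\in\Lambda_+}K_\omega\mathbf e^\omega$ solves (1.1) formally if and only if

$$4\pi^2D_z(\omega)K_\omega=-\sum_{\omega'}U_{\omega'}K_{\omega-\omega'},\qquad D_z(\omega)=k^2+2\beta\,\omega(z).\tag{2.5}$$

If $D_z(\omega)\neq0$ for all $\omega\in\Lambda_+\setminus0$, there is a unique solution with $K_0=1$. We denote this Harish-Chandra series by $\Phi_z=e_zG_z$.

**Lemma 2.1.**

(a) *Every formal solution converges in $\mathcal T$, and $\sum|K_\omega\mathbf e^\omega|\le C\exp\big(C/(d(x_2)\operatorname{Im}\tau)\big)$. Locally in $z$ and the parameters, $C$ depends only on a bound for finitely many $K_\omega$.*

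(b) *For $z\in\bar A+ib^{-1}V$ the series $\Phi_z$ exists, and*
$$\sum_{\omega\ne0}|K_\omega\mathbf e^\omega|\le\exp\big(C/(d(x_2)\operatorname{Im}\tau)\big)-1.$$
*The coefficients have a common majorant independent of $z$, locally uniformly in the parameters.*

(c) *If $|(k,z)|\to\infty$ for every $k\in P\setminus0$, then $K_\omega(z)\to0$ for each $\omega\neq0$.*

*Proof.* For $z=u+ib^{-1}\eta$ with $u,\eta\in V$,

$$\operatorname{Re}\big(D_z(\omega)/b\big)=\operatorname{Re}(b^{-1})\,k^2+2\operatorname{Re}(b)\,\omega(u).$$

Since $\omega(u)=|\omega|+(k,u-u_0)$, this is at least $c|\omega|$ outside a finite subset of $\Lambda_+$. If $u\in\bar A$, there are no exceptions, because $\omega(u)\ge0$ and $|k|\le Ck^2$ on a lattice.

Outside the exceptional set, (2.5) gives $|\omega||K_\omega|\le C\sum_{a,j}j\,|K_{\omega-ja/2}|$. The coefficients $M_\omega>0$ of

$$\exp\Big(2C\sum_{a,j}\mathbf e^{ja/2}/|a|\Big)$$

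satisfy the same relation with equality. By induction $|K_\omega|\le C'M_\omega$, with $C'=1$ in case (b). Parts (a) and (b) now follow from

$$\sum_{a,j}\frac{|\mathbf e^{ja/2}|}{|a|}\le\frac1{\pi\operatorname{Im}\tau}\sum_{a>0}\frac1{|a|\,a(x_2)}\le\frac{C}{d(x_2)\operatorname{Im}\tau}.$$

For (c), use induction on $|\omega|$. If $k\ne0$, then $D_z(\omega)\to\infty$. If $k=0$, then $D_z(\omega)$ is a non-zero constant, and $K_0$ does not occur on the right of (2.5). ∎

We call a solution *regular* if it equals $\delta f$, where $f$ is holomorphic on $\mathcal S$, $W$-invariant and $Q^\vee$-periodic in $x$.

**Proposition 2.2.** *For $\beta\notin\mathbb R$ and $\lambda\in P^+$ there is a unique formal solution*

$$\psi_\lambda=\delta(x)\,e^{-\pi i\tau\xi_\lambda^2/\beta}\sum_{\ell\ge0}f_\ell(x)\,p^\ell,\qquad f_\ell\in\mathcal P,\quad f_0=J_\lambda.$$

*It converges to a regular solution. It is analytic in the couplings and meromorphic in $\beta\notin(-\infty,0]$.*

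*Proof.* Each coefficient of $U-H_0-\Delta$ in powers of $p$ lies in $\mathcal P$. In the basis $J_\mu$, the recursion for $f_\ell$ has denominators $\xi_\mu^2-\xi_\lambda^2+\beta\ell$. They do not vanish for non-real $\beta$ and $\ell\geq1$, and only finitely many vanish near any given $\beta>0$.

Expanded in $\mathcal T$, the result is a formal solution of (2.5) with $z=z_\lambda:=-\xi_\lambda/\beta$. Lemma 2.1(a) gives convergence there and the stated dependence on parameters. The Laurent series $\sum f_\ell p^\ell$ is $W$-invariant, and its domain of absolute convergence is convex in $x_2$. It therefore converges on $\mathcal S$. ∎

### 2.4 Gamma products

Define

$$\mathsf c(y;g,g')=\frac{\Gamma(y)\,\Gamma(y+\frac12)}{\Gamma\big(y+\frac{g+g'}2\big)\,\Gamma\big(y+\frac{1+g-g'}2\big)},\qquad \mathsf B(y;g,g')=y\,\mathsf c(y;g,g')\,\mathsf c(y;1-g,g'),$$

and $\mathsf r(y;g,g')=y^{-g}/\mathsf c(y;g,g')$. In sectors avoiding the negative axis, Stirling's formula gives

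$$\log\mathsf r(y)=\frac{g(g-1)+g'(g'-1)}{4y}+O(y^{-2}),\qquad \log \mathsf B(y)=-2\log\mathsf r(y)+O(y^{-2}).\tag{2.6}$$

An index $a$, or $(\alpha,n)$, means that $(g,g')=(g_a,g'_a)$ for $a=(\alpha,\cdot)+n$. The starred pairs are thus $(g_0,g_3)$ for even $n$ and $(g_1,g_2)$ for odd $n$. By (2.6) the following limits exist:

$$w_\alpha(\zeta)=\delta_\alpha(\zeta)\lim_{N\to\infty}N^{-\epsilon_\alpha}\prod_{n=0}^N\mathsf r^*_{\alpha,n}\big(\beta_\alpha(n+\zeta)\big)\prod_{n=1}^N\mathsf r^*_{\alpha,n}\big(\beta_\alpha(n-\zeta)\big),\tag{2.7}$$

$$\mathcal N_\lambda=\prod_{\alpha>0}\ \lim_{N\to\infty}N^{\epsilon_\alpha}\prod_{n=1}^N\mathsf B_{\alpha,n}\big(n\beta_\alpha+(\xi_\lambda,\alpha^\vee)\big).\tag{2.8}$$

In (2.7) we take principal branches on the strip $(0,1)+ib^{-1}\mathbb R$. Put $w(z)=\prod_{\alpha>0}w_\alpha((\alpha,z))$. For non-real $\beta$ the constant $\mathcal N_\lambda$ is finite and non-zero.

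**Lemma 2.3.**

(a) *The function $w_\alpha$ extends meromorphically to $\mathbb C$. It has no poles in the closed strip and no zeros in the open strip. For each simple affine root $a$, the product $w(z)\,\mathsf c_a^*(\beta_\alpha a(z))$ is invariant under the reflection $s_a$.*

(b) *As $\operatorname{Im}\zeta\to\pm\infty$ in the closed strip, $w_\alpha(\zeta)\sim\delta_\alpha(\zeta)(\mp i\zeta)^{-\epsilon_\alpha}$ uniformly.*

(c) *If $\beta\in-i\mathbb R_+$, then $|w|^2$ is a constant multiple of $\mathsf M$ on $A$.*

(The proof is in Appendix A.1.)

## 3 Key result and special cases

### 3.1 The connection formula

Applying (2.3) to the starred Harish-Chandra series gives solutions on $\mathcal T^*$:

$$\widetilde\Phi_z(x,\tau)=(-i\tau)^{\epsilon-r/2}\,e^{\pi i\beta(x-z)^2/\tau}\,G_z^*(-x/\tau,-1/\tau).$$

For $h\in\mathcal P$ define

$$\Psi[h](x,\tau)=\int_Vw(z)\,h(z)\,\widetilde\Phi_z(x,\tau)\,d\eta,\qquad z=u+ib^{-1}\eta,\quad u\in\bar A.\tag{3.1}$$

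By Lemmas 2.1(b) and 2.3, the integrand has Gaussian decay for every $\tau$ in the upper half-plane. Thus $\Psi[h]$ solves (1.1) on $\mathcal T^*$. By Cauchy's theorem it does not depend on $u$.

**Theorem 3.1.** *Assume (1.2), and let $\beta\notin\mathbb R$. For every $\lambda\in P^+$,*

$$\psi_\lambda=\mathcal N_\lambda\,\Psi[P_\lambda]\qquad\text{on }\mathcal S\cap\mathcal T^*.\tag{3.2}$$

*The identity extends to $\beta>0$ as an identity of meromorphic functions of $\beta$.*

(The proof is in Section 5.)

To obtain the limit at $\tau=0$, take $x\in A$ and $u=x$ in (3.1). The Gaussian becomes $(-i\tau)^{-r/2}e^{-\pi i\eta^2/\tau}$, an approximate identity. By Lemma 2.1(b), $G_z^*=1+O(|\tau|)$ as $\tau\to0$ non-tangentially. Hence

$$(-i\tau)^{-\epsilon}\Psi[h](x,\tau)\longrightarrow w(x)h(x).\tag{3.3}$$

**Corollary 3.2.** *Under the assumptions of Theorem 3.1, formula (1.3) holds locally uniformly for $x\in A$ as $\tau\to0$ non-tangentially.*

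### 3.2 The Heun equation

Let $R=C_1$. By the uniqueness in Proposition 2.2, $\psi_n$ is the solution of [1] up to a factor depending only on $\tau$. Its limit (1.3) is $w(x)$ times a multiple of the Askey–Wilson polynomial

$${}_4\phi_3\left(\begin{matrix}q^{-n},\ q^{n+g_0+g_1},\ t_1e^{2\pi ix},\ t_1e^{-2\pi ix}\\ t_1t_2,\ t_1t_3,\ t_1t_4\end{matrix};q,q\right),\qquad q=e^{-2\pi i/\kappa}.$$

Formula (2.4) converts the four Heun couplings into the four Askey–Wilson parameters.

### 3.3 Imaginary level

For imaginary $\beta$ and $\tau=it$, equation (1.1) is a Schrödinger equation on $A$ with a real time-dependent potential. Its evolution from $t=\infty$ to $t=0$ is given exactly by the following result.

**Corollary 3.3.** *Assume (1.2), and let $\beta\in-i\mathbb R_+$. For each $t>0$ the functions $\psi_\lambda(\cdot,it)$ form an orthogonal basis of $L^2(A)$. As $t\to0$, the functions $t^{-\epsilon}\psi_\lambda(\cdot,it)$ converge in $L^2(A)$ to $\mathcal N_\lambda wP_\lambda$. In particular,*

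$$\|\delta J_\lambda\|=|\mathcal N_\lambda|\,\|wP_\lambda\|.\tag{3.4}$$

(The proof is in Section 5.5.)

**Remark 3.4.** Our proof uses no norm formula, so (3.4) provides an independent check. Suppose each root has four equal couplings, and put $y_\alpha=(\xi_\lambda,\alpha^\vee)$. The Heckman–Opdam norm $\|\delta J_\lambda\|^2$ is proportional to $\prod_{\alpha>0}\mathsf B(y_\alpha)^{-1}$. Then (3.4) says that $\|wP_\lambda\|^2$ is proportional to $\prod_{\alpha>0}\prod_{n\in\mathbb Z}\mathsf B(y_\alpha+n\beta_\alpha)^{-1}$. Up to a factor independent of $\lambda$, this equals

$$\prod_{\alpha>0}\frac{(Q^{y_\alpha};Q)_\infty\,(Q^{y_\alpha+1};Q)_\infty}{(Q^{y_\alpha+g_\alpha};Q)_\infty\,(Q^{y_\alpha+1-g_\alpha};Q)_\infty},\qquad Q=q_\alpha^2,$$

which is Macdonald's norm formula, proved by Cherednik [3].

## 4 Crossing a wall

We use the following form of the Levinson–Domar theorem [4].

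**Lemma 4.1.** *Let $f$ be holomorphic near a closed ball in $\mathbb C^r$, and let $d$ be the distance to a finite union of real hyperplanes. If $\log|f|\le M/d$ in the ball, then $\log|f|\le CM$ in the concentric ball of half the radius. The constant $C$ does not depend on $f$ or $M$.*

(The proof is in Appendix A.2.)

Let $\Lambda$ be the lattice of affine functions with $k\in\frac12P$ and $n\in\frac12\mathbb Z$. Call $z$ *generic* if $D_z(\omega)\ne0$ for all $\omega\in\Lambda\setminus0$ and $a(z)\ne0$ for all affine roots $a$. This condition is $\widehat W$-invariant. It implies $2\beta_\alpha a(z)\notin\mathbb Z$, because $D_z(ja/2)$ is a non-zero multiple of $j(j+2\beta_\alpha a(z))$.

**Lemma 4.2.** *Let $a=(\alpha,\cdot)+n$ be a simple affine root and $s=s_a$. Let $z$ be generic and $y=\beta_\alpha a(z)$. For $g\in\{g_a,1-g_a\}$ put $\mathsf c=\mathsf c(\cdot;g,g_a')$. Then*

$$\hat a^{-g}\big(\mathsf c(-y)\Phi_z+\mathsf c(y)\Phi_{sz}\big)$$

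*extends holomorphically near every point where $x_2$ lies in the open facet $a=0$ of $A$ and $|(\alpha,x_1)|<1$. The extension is $s$-invariant, and it is bounded locally uniformly on compact sets of generic $z$.*

*Proof.* Let $\phi_y(\hat a)=e^{\pi iy\hat a}(1+O(e^{\pi i\hat a}))$ be the series solution of

$$-(\alpha,\alpha)\phi''+U_a\phi=\pi^2(\alpha,\alpha)y^2\phi.$$

By Gauss's connection formula, $F_y=\mathsf c(-y)\phi_y+\mathsf c(y)\phi_{-y}$ is a multiple of

$$\sin^g\tfrac{\pi\hat a}2\,\cos^{g'_a}\tfrac{\pi\hat a}2\ {}_2F_1\Big(\tfrac{g+g_a'}2+y,\ \tfrac{g+g'_a}2-y;\ g+\tfrac12;\ \sin^2\tfrac{\pi\hat a}2\Big),$$

with ${}_2F_1$ divided by $\Gamma(g+\frac12)$ if necessary. Thus $\hat a^{-g}F_y$ is even and holomorphic for $|\operatorname{Re}\hat a|<1$. The contiguous relations express $\cos(\pi\hat a)F_y$ as a linear combination of $F_{y-1},F_y,F_{y+1}$.

We first construct a formal solution out of these functions. Fix a point $u_a$ in the open facet, and call $\omega(u_a)$ the *depth* of $\omega$. The series $U-U_a$ is $s$-invariant and has only terms of positive depth, finitely many below any bound. It is therefore a series in $s$-invariant exponentials $\mathbf e^{\omega'}$, with coefficients polynomial in $\cos\pi\hat a$.

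The factor $\mathsf e=e_ze^{-\pi iy\hat a}=e_{sz}e^{\pi iy\hat a}$ is $s$-invariant. The operator $\frac{4\pi\beta}i\partial_\tau-\Delta+U_a$ multiplies

$$\mathsf e\,\mathbf e^{\omega'}F_{y+j}(\hat a),\qquad j\in\mathbb Z,\tag{4.1}$$

by $4\pi^2D_z(\omega'+ja/2)$. Since $z$ is generic, recursion on the depth gives a formal solution of (1.1) that starts with $\mathsf eF_y$. It has finitely many terms (4.1) at each depth.

Split each $F_{y+j}$ into its $\phi_{y+j}$ and $\phi_{-y-j}$ parts. Since $2y\notin\mathbb Z$, the two resulting series solve (1.1) separately. Their frequencies are well ordered, first by depth and then by $|\omega|$. For generic $z$ such a solution is determined by its constant term: the least frequency of a non-zero difference would satisfy $D_z(\omega)=0$. The two series are therefore $\mathsf c(-y)\Phi_z$ and $\mathsf c(y)\Phi_{sz}$.

It remains to prove convergence across the wall. Consider the partial sums by depth, multiplied by $\hat a^{-g}$. They are holomorphic and $s$-invariant near the given point. On the side of $\mathcal T$, Lemma 2.1(a) bounds them by $\exp(C/d(x_2))$. The same bound holds on the other side by symmetry. By Lemma 4.1 they are locally bounded, so they converge by Vitali's theorem. ∎

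For an alcove $A'=vA$, put $\Phi_z^{A'}=v\Phi_{v^{-1}z}$. This is a solution on $\{x_2\in A'\}$ with leading term $e_z$.

**Corollary 4.3.** *Let $A'$ and $A''$ be adjacent alcoves, separated by an affine root $a$ positive on $A'$. Suppose that $z$ is generic and $g=g_a\notin\frac12+\mathbb Z$. Continuation through the gap $0<\pm(\alpha,x_1)<1$ gives*

$$\Phi^{A'}_z=\mathsf B_a(y)\,\Phi^{A''}_z+\mathsf R^\pm_a(y)\,\Phi^{A''}_{s_az},\qquad y=\beta_\alpha a(z),$$

$$\mathsf R^\pm_a(y)=\frac y{2\cos\pi g}\Big(e^{\mp\pi ig}\,\mathsf c_{1-g}(y)\mathsf c_g(-y)+e^{\pm\pi ig}\,\mathsf c_g(y)\mathsf c_{1-g}(-y)\Big),$$

*where $\mathsf c_g=\mathsf c(\cdot;g,g_a')$.*

*Proof.* By symmetry we may take $A'=A$. On the far side of the gap, the two combinations in Lemma 4.2 equal their own reflections multiplied by $e^{\mp\pi ig}$ and $-e^{\pm\pi ig}$ respectively. Solve for $\Phi_z$ using

$$\mathsf c_{1-g}(y)\mathsf c_g(-y)-\mathsf c_g(y)\mathsf c_{1-g}(-y)=\frac{2\cos\pi g}y,$$

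which follows from Euler's reflection formula. ∎

## 5 Proof of key result

Both sides of (3.2) are meromorphic in $\beta\notin(-\infty,0]$ and real-analytic on the convex set (1.2). For the integral this follows from the locally uniform Gaussian bound, with $\eta$ as integration variable. It therefore suffices to prove (3.2) for $\beta\in-i\mathbb R_+$ and for couplings in the open subset of (1.2) where

$$g_0>g_3>1,\quad g_1>g_2>1\ \ \text{for special roots},\qquad g>1\ \ \text{for all other roots}.\tag{5.1}$$

By continuity we may also remove a null set of couplings. We thus assume, for all $\alpha$, $\nu$ and $\mu\in P^+$,

$$g_{\alpha\nu}\notin\tfrac12+\mathbb Z,\qquad 2(\xi_\mu,\alpha^\vee)\notin\mathbb Z,\qquad (\xi_\mu,\alpha)\notin|\beta|\mathbb Z.\tag{5.2}$$

### 5.1 Orthogonality

For real $x$ put $\psi_\mu^\dagger(x,\tau)=\overline{\psi_\mu(x,-\bar\tau)}$. It solves (1.1) with $\beta$ replaced by $-\beta$. The next lemma needs neither (5.1) nor (5.2).

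**Lemma 5.1.** *For every regular solution $\psi$, the integral $\int_A\psi\,\psi_\mu^\dagger\,dx$ is independent of $\tau$. For each $t>0$ the $\psi_\mu(\cdot,it)$ form an orthogonal basis of $L^2(A)$, with $\|\psi_\mu\|=\|\delta J_\mu\|$.*

*Proof.* Realize $H_0$ as the self-adjoint operator that is diagonal in the basis $\delta J_\mu$. Its domain contains $\delta f$ for every smooth invariant $f$, and it is symmetric on such functions for the bilinear form $\int_A$. The difference $-\Delta+U-H_0$ is multiplication by a bounded function of size $O(|p|)$. This proves the first claim.

For $\tau=it$ this difference is real, and its norm is integrable at $t=\infty$. The Dyson series therefore defines a unitary wave operator from time $\infty$ to time $t$. It maps $\delta J_\mu$ to $\psi_\mu(\cdot,it)$. ∎

### 5.2 The integral is a regular solution

**Lemma 5.2.** *For every $h\in\mathcal P$, $\Psi[h]$ extends to a regular solution.*

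*Proof.* Under (2.3), the action of $\widehat W$ on starred solutions becomes its ordinary action on $x$. Also, $\hat a$ becomes $-a(x)/\tau$, and the condition $|(\alpha,x_1)|<1$ becomes $|(\alpha,x_2)|<1$.

Let $a$ be a simple affine root, and choose $u$ in (3.1) on the facet $a=0$. Then the contour and $h$ are invariant under $s=s_a$, so

$$\frac{\Psi[h]}\delta=\frac12\int_Vh(z)\,\frac{w(z)\widetilde\Phi_z+w(sz)\widetilde\Phi_{sz}}{\delta}\,d\eta.$$

Almost every $z$ on the contour is generic. By Lemma 2.3(a), the numerator is then proportional to $\mathsf c_a^*(-y)\widetilde\Phi_z+\mathsf c_a^*(y)\widetilde\Phi_{sz}$. Moreover, $\delta$ is $a(x)^{g_a^*}$ times an $s$-invariant function without zeros near the facet. By Lemma 4.2, the integrand is holomorphic and $s$-invariant near each point of $\mathcal S$ with $x_1$ in the open facet.

Away from the wall, Lemma 2.1(b) bounds the integrand by $Ce^{-c\eta^2}e^{C/d(x_1)}$. Lemma 4.1 then bounds it by $Ce^{-c\eta^2}$ across the wall. So $f=\Psi[h]/\delta$ extends invariantly across every facet.

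By reflection, $f$ becomes a $\widehat W$-invariant holomorphic function on $\mathcal S$, except where $x_1$ lies on two or more walls. These strata are removable, in order of decreasing dimension. Indeed, for fixed $\tau$ each lies in a set linearly equivalent to $\mathbb R^2\times\mathbb C^{r-2}$. Hartogs' continuity principle applies to the curves $\zeta_1^2+\zeta_2^2=-\varepsilon$, which avoid $\mathbb R^2$ and whose limit meets it only at the origin. ∎

### 5.3 The expansion is finite

**Lemma 5.3.** *$\Psi[h]$ is a finite linear combination of the $\psi_\mu$.*

*Proof.* Take $\tau=ibt$ with $t\ge1$, so that $\operatorname{Im}(-1/\tau)$ is a positive constant times $1/t$. Let $x$ be in a bounded set, with $x_1\in A$. By Lemmas 2.1(b) and 2.3(b),

$$|\Psi[h]|\le Ce^{Ct/d(x_1)}\int_Ve^{-c\eta^2/t+C|\eta|}\,d\eta\le e^{Ct/d(x_1)}.$$

Hence $\log|\Psi[h]/\delta|\le Ct/d(x_1)$ in a fixed complex neighbourhood of $V$. Lemmas 5.2 and 4.1 give $|\Psi[h]/\delta|\le e^{Ct}$ on $V$.

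On the same ray $\psi_\mu^\dagger=O\big(e^{-\pi t\xi_\mu^2\operatorname{Re}(1/b)}\big)$. The constant $\int_A\Psi[h]\psi_\mu^\dagger\,dx$ therefore vanishes as soon as $\pi\xi_\mu^2\operatorname{Re}(1/b)>C$. The basis property in Lemma 5.1 completes the proof. ∎

### 5.4 The expansion is triangular

We compare the two sides far out in $\mathcal T^*$. Fix $u\in A$ and a unit vector $v$ in the open dominant chamber, with $(k,v)\ne0$ for all $k\in P\setminus0$. Choose dominant $\gamma_j\in Q^\vee$ with $|\gamma_j|\to\infty$ and $\gamma_j/|\gamma_j|\to v$. Put

$$\tau=it/b,\qquad x^j=u+\tau(u_0+\gamma_j),$$

$$E_\mu^j=\delta(x^j)\,e^{-2\pi i(\mu,x^j)-\pi i\tau\xi_\mu^2/\beta}\prod_{\alpha>0}(\alpha,\gamma_j)^{-\epsilon_\alpha}.$$

**Lemma 5.4.** *As $j\to\infty$ with $t$ fixed, the following hold.*

(a) *$\Psi[m_\lambda](x^j,\tau)/E^j_\lambda\to1$.*

(b) *Continue $\psi_\mu$ to $x^j$ along a minimal gallery from $A$ to $A+\gamma_j$, keeping $x_1=u$. If $t$ is sufficiently large, then $\psi_\mu(x^j,\tau)/E_\mu^j\to\mathcal N_\mu$.*

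*Proof of (a).* Since $x^j\in u+ib^{-1}V$, we may write $z=x^j+ib^{-1}\eta$ in (3.1). The factor $G_z^*$ is bounded, and it tends to $1$ for each $\eta$, by Lemma 2.1(b,c). By Lemma 2.3(b), the quotient

$$\frac{w(z)\,m_\lambda(z)}{w(x^j)\,e^{-2\pi i(\lambda,x^j)}}$$

is bounded by $Ce^{C|\eta|}$ and tends to $e^{2\pi(\xi_\lambda,\eta)/b}$. The claim follows by dominated convergence, because

$$(-i\tau)^{-r/2}\int_Ve^{-\pi i\eta^2/\tau+2\pi(\xi_\lambda,\eta)/b}\,d\eta=e^{-\pi i\tau\xi_\lambda^2/\beta}$$

and $(-i\tau)^\epsilon w(x^j)\sim\delta(x^j)\prod_{\alpha>0}(\alpha,\gamma_j)^{-\epsilon_\alpha}$.

*Proof of (b).* We proceed in four steps.

*Step 1: deformation to generic $z$.* The coefficients $K_\omega(z)$ with $n=0$ are those of the classical Harish-Chandra series with spectral parameter $\xi=-\beta z$. They have poles only where $2(\xi,\alpha^\vee)\in\mathbb Z$ for some $\alpha$. At $\xi=\xi_\mu$ they are the coefficients of $\delta J_\mu$, normalized to leading coefficient $1$ [10, Sections 4.2 and 4.4]. For $n>0$ the denominators $D_{z_\mu}(\omega)$ are not real.

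By (5.2) and Lemma 2.1(a), $\Phi_z$ is therefore holomorphic in $z$ near $z_\mu$. We have $\psi_\mu=\vartheta\,\Phi_{z_\mu}$, where $\vartheta$ is the constant in $\delta(x^j)\sim\vartheta\,e^{-2\pi i(\xi_0,x^j)}$.

Since $\beta$ is imaginary, $|D_z(\omega)|\to\infty$ along $\Lambda$, uniformly for $z$ near $z_\mu$. We can thus choose a small circle around $z_\mu$, in a complex line, on which $z$ is generic and $|D_z(\omega)|\ge c$ for all $\omega\in\Lambda\setminus0$. The same bound holds on the $\widehat W$-orbits of these points.

*Step 2: crossing the walls.* Let $z$ be on the circle, and put $A'=A+\gamma_j$. The gallery crosses the walls $a=n-(\alpha,\cdot)$ with $\alpha>0$ and $1\le n\le(\alpha,\gamma_j)$. There are $L=O(|\gamma_j|)$ of them, and each is crossed in the gap with the minus sign. Corollary 4.3 gives

$$\Phi_z=\Pi_j(z)\,\Phi_z^{A'}+\sum_{I\ne\emptyset}C_I\,\Phi^{A'}_{z_I},\qquad \Pi_j(z)=\prod_{a}\mathsf B_a(\beta_\alpha a(z)).\tag{5.3}$$

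Here $I$ runs over sets of crossed walls, and $z_I$ is obtained from $z$ by reflecting successively in the walls of $I$.

All arguments $y$ that occur lie in a fixed vertical strip, at positive distance from $\frac12\mathbb Z$. Stirling's formula therefore gives $|C_I|\le C^L$. By (2.6), $\Pi_j$ and $1/\Pi_j$ grow at most polynomially in $|\gamma_j|$.

For large $t$, the sum $\sum|U_\omega\mathbf e^\omega|$ is small at $x_2=u_0$. Since $|D|\ge c$, recursion (2.5) then bounds every $\Phi^{A'}_{z_I}/e_{z_I}$ at $x^j$ by $2$. By Lemma 2.1(c) and dominated convergence, $\Phi^{A'}_z/e_z\to1$ at $x^j$.

*Step 3: the reflected waves are negligible.* Write $z=u_z+ib^{-1}\eta_z$ with real $u_z,\eta_z$. Then $u_z$ is close to $-\xi_\mu/|\beta|$. By (5.2) it lies inside an alcove $A_0$ of the antidominant chamber.

A minimal gallery from $A_0$ to $A$, followed by ours, is minimal. Indeed, its two parts cross walls $(\alpha,\cdot)=n$ with $n\le0$ and $n\ge1$ respectively. Use $A'$ as base alcove for the Bruhat order. The alcove of $u_{z_I}$ corresponds to a proper subword of a reduced word for $A_0$, so it is strictly smaller than $A_0$ [12, Section 5.10]. Hence $z_I$ is reached from $z$ by a non-empty chain of reflections $z'\mapsto s_az'$, each in a wall separating $u_{z'}$ from $A'$.

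For one such reflection, put $y=\beta_\alpha a(z')$. At $x^j$,

$$\log\Big|\frac{e_{s_az'}}{e_{z'}}\Big|=2\pi\operatorname{Im}(y\hat a)=\frac{4\pi t\operatorname{Re}b}{(\alpha,\alpha)}\,a(u_{z'})\,a(u_0+\gamma_j)+O(|a(u_{z'})|).$$

The two values of $a$ have opposite signs and are bounded away from zero. For large $t$ the expression is thus at most $-ct\,|a(u_{z'})\,a(u_0+\gamma_j)|$. In the first reflection of the chain, the absolute values of the two factors add up to $|(\alpha,u_0+\gamma_j-u_z)|\ge c|\gamma_j|$. Consequently

$$|e_{z_I}/e_z|\le e^{-ct|\gamma_j|},$$

with $c$ independent of $t$. For large $t$ this outweighs the factor $(2C)^L$ in (5.3). Hence $\Phi_z(x^j)/(\Pi_j(z)\,e_z(x^j))\to1$ boundedly on the circle.

*Step 4: return to $z_\mu$.* The continued function $\Phi_z$ is holomorphic in $z$ near the circle. Its negative Laurent coefficients vanish for $(x,\tau)\in\mathcal T$, and hence along the whole gallery. So it extends holomorphically to the disc, and its value at the centre is the continuation of $\Phi_{z_\mu}$.

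The function $\Pi_j$ is holomorphic and has no zeros in the disc. By the mean value property, the limit in Step 3 also holds at $z_\mu$. There $\beta_\alpha a(z_\mu)=n\beta_\alpha+(\xi_\mu,\alpha^\vee)$, and (2.8) gives (b). ∎

By Lemma 5.3, $\Psi[m_\lambda]=\sum_\mu a_\mu\psi_\mu$ is a finite sum. This identity persists along the galleries. Apply Lemma 5.4 with one value of $t$ that is large enough for all $\mu$ in the sum. The numbers $(\mu,v)$ are distinct, and

$$\log|E_\mu^j/E_\lambda^j|=2\pi\operatorname{Im}\tau\,(\mu-\lambda,\gamma_j)+O(1).$$

It follows that $a_\lambda=1/\mathcal N_\lambda$, and that $(\mu,v)\le(\lambda,v)$ whenever $a_\mu\ne0$. The admissible directions $v$ are dense in the chamber, so only $\mu\le\lambda$ occur. Inverting this triangular system gives

$$\psi_\lambda=\mathcal N_\lambda\Psi[h_\lambda],\qquad h_\lambda=m_\lambda+\text{lower terms}.\tag{5.4}$$

### 5.5 Identification of the polynomials

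We show that the limit (3.3) holds in $L^2(A)$ for $h=h_\lambda$ and $\tau=it$. By (2.1) and (2.2), the potential $\widetilde U=U-4\pi\beta\epsilon/t$ equals, on $A$,

$$\widetilde U=\sum_{a>0}\frac{(\alpha,\alpha)}{a(x)^2}\Big((\sigma_a-\sigma_a')\frac{\varrho_a^2}{\sinh^2\varrho_a}+\sigma_a'\frac{(2\varrho_a)^2}{\sinh^22\varrho_a}\Big),\qquad \varrho_a=\frac{\pi a(x)}{2t}.$$

Here $\sigma_a$ and $\sigma_a'$ are the values of $g(g-1)$ at the two starred couplings of $a$. Condition (5.1) gives $\sigma_a\ge\sigma_a'>0$. Hence $\widetilde U$ is positive and increasing in $t$.

Since $\psi_\lambda(\cdot,it)$ solves a Schrödinger equation,

$$\frac d{dt}\int_A\big(|\nabla\psi_\lambda|^2+\widetilde U|\psi_\lambda|^2\big)\,dx=\int_A\frac{\partial\widetilde U}{\partial t}\,|\psi_\lambda|^2\,dx\ge0.$$

No boundary terms arise, because all couplings exceed $1$. Thus $\psi_\lambda(\cdot,it)$ stays bounded in $H^1(A)$ as $t\to0$. As $\epsilon$ is imaginary, $|t^{-\epsilon}|=1$. Rellich's theorem, (3.3) and (5.4) now give

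$$t^{-\epsilon}\psi_\lambda(\cdot,it)\longrightarrow\mathcal N_\lambda wh_\lambda\quad\text{in }L^2(A).$$

By Lemma 5.1, the functions $wh_\lambda$ are pairwise orthogonal. By Lemma 2.3(c), the $h_\lambda$ are therefore orthogonal for the weight $\mathsf M$. They are also monic and triangular, so $h_\lambda=P_\lambda$. This proves Theorem 3.1. ∎

The same argument proves (3.4) under (5.1) and (5.2). Both sides of (3.4) are real-analytic in the couplings, so it holds throughout (1.2). Pointwise convergence together with equality of the norms implies convergence in $L^2$. With Lemma 5.1, this proves Corollary 3.3. ∎

## 6 Final remarks

Theorem 3.1 treats the solutions that deform Jacobi polynomials. It does not treat $\Phi_z$ for general $z$. There we expect $P_\lambda$ to be replaced by a non-polynomial eigenfunction of the Macdonald–van Diejen operators, generalizing the kernel of [16]. Constructing this function as a limit at $\tau=0$ would require further estimates.

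We have also left out the ray $\kappa\ge0$. It contains the stationary equation and the integrable levels of [5, 11] with positive couplings. On this ray the lower bound for $D_z(\omega)$ in Lemma 2.1 fails.

Finally, if the last two conditions in (1.2) are violated, poles of $w$ enter the strip. We expect them to contribute discrete terms to (3.2), as happens for the Askey–Wilson orthogonality measure.

## Appendix A. Details and proofs

### A.1 Proof of Lemma 2.3

(a) The product formulas for sine and cosine show that $\delta_\alpha(\zeta)$ is a normalized limit of the powers $(n\pm\zeta)^g$ that occur in (2.7). These powers cancel, and

$$w(z)=\lim_{N\to\infty}C_N\prod_{a>0,\ n\le N}\frac1{\mathsf c_a^*(\beta_\alpha a(z))},\tag{A.1}$$

with constants $C_N$ independent of $z$. The same holds for each $w_\alpha$, and the convergence is locally uniform. This gives the meromorphic continuation.

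The zeros of $1/\mathsf c^*_a(y)$ are real and non-positive. By (1.2), its poles are real and negative. On the closed strip $\operatorname{Re}(y/b)\ge0$, with strict inequality in the interior. This proves the claims about zeros and poles.

A simple reflection $s_a$ permutes the positive affine roots other than $a$ and preserves their couplings. At the cutoff in (A.1), it replaces a bounded number of factors by equally many with the same couplings. By (2.6) their quotient tends to $1$, which proves the invariance.

(b) On the strip, $|n\pm\zeta|$ is comparable to $n+|\zeta|$ for large $|\zeta|$. The arguments $\beta_\alpha(n\pm\zeta)$ stay in a sector avoiding the negative axis. In (2.6), both the error terms and the part that alternates with $n$ sum to $O(1/|\zeta|)$. The remaining part of $\log(w_\alpha/\delta_\alpha)$ is

$$-\frac{\epsilon_\alpha}2\Big(\frac{\Gamma'}\Gamma(\zeta)+\frac{\Gamma'}\Gamma(1-\zeta)\Big)=-\epsilon_\alpha\log(\mp i\zeta)+O(1/|\zeta|).$$

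(c) For imaginary $\beta$, formula (A.1) shows that $w_\alpha(\zeta)\overline{w_\alpha(\bar\zeta)}$ is a normalized product of the factors $1/\mathsf c^*_{\alpha,n}(\pm\beta_\alpha(\zeta+n))$, over all $n\in\mathbb Z$ and both signs. It is even and $2$-periodic.

Its zeros are given by $e^{\pm2\pi i\zeta}=q_\alpha^{-j}$ and its poles by $t_{\alpha l}e^{\pm\pi i\zeta}=q_\alpha^{-j}$, with $j\ge0$. These are the zeros and poles of the factor of $\mathsf M$ belonging to $\pm\alpha$, with the same multiplicities. For both functions, the third logarithmic derivative is the absolutely convergent sum of $\pm2(\zeta-\zeta_0)^{-3}$ over the zeros and poles $\zeta_0$. Their quotient is therefore the exponential of a quadratic polynomial. Being even and periodic, it is constant. ∎

### A.2 Proof of Lemma 4.1

We use a classical device of Hardy and Littlewood. The function $\varphi=\log^+|f|$ is subharmonic and satisfies $\int\varphi^{1/2}\le CM^{1/2}$ over the ball. Let $\varrho(x)$ be the distance to the boundary of the ball, and put $S=\sup\varrho^{4r}\varphi<\infty$.

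On the ball of radius $\varrho(x)/2$ about $x$, we have $\varphi\le CS\varrho(x)^{-4r}$. The mean value inequality gives

$$\varphi(x)\le C\varrho(x)^{-2r}\big(S\varrho(x)^{-4r}\big)^{1/2}M^{1/2}.$$

Thus $S\le C(SM)^{1/2}$, and so $S\le CM$. ∎
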